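\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\one}{\mathbf{1}}

\title[Effective quantum unique ergodicity on odd orthogonal groups]{Effective quantum unique ergodicity for newforms on odd orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
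We prove quantum unique ergodicity in the level aspect, with a power-saving rate, for newforms on anisotropic groups $\SO_{2n+1}$ with $n\geq 5$. There is no exceptional set of forms, the level may be prime, and the rate is uniform in the weight and eigenvalue. This covers holomorphic forms on compact orthogonal Shimura varieties. We deduce it from two results: the self-dual overlattices of a lattice of large level equidistribute unless the lattice has a short vector, and Hecke eigenforms have little mass on lattices with a short vector.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Quantum unique ergodicity is the assertion that the mass $|\varphi|^2$ of a Hecke eigenform $\varphi$ becomes equidistributed as the complexity of $\varphi$ grows. For Maa{\ss} forms of large eigenvalue on the modular surface, it was conjectured by Rudnick and Sarnak \cite{RS} and proved by Lindenstrauss \cite{Lin} and Soundararajan \cite{Sound}. For holomorphic forms of large weight, it is due to Holowinsky and Soundararajan \cite{HS}. Kowalski, Michel, and VanderKam \cite{KMV} conjectured the analogue for newforms on $\Gamma_0(N)$ as $N\to\infty$. This was proved by Nelson \cite{Nelson} for squarefree $N$ and by Nelson, Pitale, and Saha \cite{NPS} in general.

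In each case one expects a rate of convergence that saves a power of the conductor and holds for every form. Thorner \cite{Th22} obtained a logarithmic rate for Maa{\ss} forms outside a very small exceptional set, and he showed that a sufficiently strong Landau--Siegel zero removes the exceptions in a range of eigenvalues. The nonexistence of such zeros has since been announced \cite{OpenAI}, and Huang \cite{Huang}, Thorner \cite{Th26}, and Zenz \cite{Zenz} have obtained a logarithmic rate for all forms. The rate in \cite{Nelson,NPS} is also logarithmic when $N$ is squarefree.

The proofs of these rates use Watson's formula \cite{Watson}, which has no known counterpart for general test functions in higher rank. The ergodic method does extend to higher rank \cite{SV}, but it needs invariance under a fixed split torus, which is unavailable for forms of fixed weight and large prime level. For holomorphic forms beyond $\GL_2$, see the work of J\"a\"asaari, Lester, and Saha \cite{JLS}, which treats Saito--Kurokawa lifts under the generalized Riemann hypothesis.

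We prove the analogue of the Kowalski--Michel--VanderKam conjecture for anisotropic odd orthogonal groups of absolute rank at least five, with a power saving. Let $k$ be a totally real field with integers $\oo$ and adeles $\A$. Let $(V,Q)$ be an anisotropic quadratic space over $k$ of dimension
\[
m=2n+1,\qquad n\geq 5,
\]
with bilinear form $B(v,w)=Q(v+w)-Q(v)-Q(w)$. Put $G=\SO(V)$. The quotient $[G]=G(k)\backslash G(\A)$ is compact, and we write $\mu$ for its invariant probability measure. Fix an $\oo$-lattice $L\subset V$ and a finite set $S$ of primes, containing those that divide $2$ or the different, outside of which $L$ is self-dual. Put $K_\pp=\SO(L_\pp)$ and $K^S=\prod_{\pp\notin S}K_\pp$.

Let $\nn$ be an integral ideal coprime to $S$, of norm $N=\Nm\nn$. For $\pp\notin S$, write $L_\pp=\oo_\pp e\perp(W\oplus W')$ with $W$ and $W'$ totally isotropic of rank $n$. If $r=\mathrm{ord}_\pp\nn$, define
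\begin{equation}
\label{eqn:level}
\begin{gathered}
U=W\oplus\pp^rW',\qquad M_\pp=\oo_\pp e\perp U,\\
K(\pp^r)=\{g\in G(k_\pp)\colon gM_\pp=M_\pp,~ge-e\in\pp^rM_\pp^*\},
\end{gathered}
\end{equation}
where the star denotes the dual lattice. Put $M_\pp=L_\pp$ for $\pp\in S$, and put $K(\nn)=\prod_{\pp\notin S}K(\pp^r)$. These are the level groups in Gross's theory of newforms for $\SO_{2n+1}$ \cite{Gross,Tsai}. The same definition gives $\Gamma_0(N)$ when $n=1$ and the paramodular groups \cite{RoSc} when $n=2$.

For $\fl\notin S$, let $T_\fl$ be Kneser's neighbor operator, recalled in Section \ref{subsec:lattices}. By a {\it Hecke eigenform of level $\nn$}, we mean a unit vector $\varphi\in L^2([G],\mu)$ that is invariant under $K(\nn)$ and is an eigenfunction of $T_\fl$ for all $\fl\notin S$ with $\fl\nmid\nn$. Every newform of level $\nn$ qualifies. We impose nothing at the real places or at the primes in $S$. Put $d\mu_\varphi=|\varphi|^2d\mu$.

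\begin{theorem}
\label{thm:QUE}
Let $\varphi$ be a Hecke eigenform of level $\nn$, and let $N=\Nm\nn$.
\begin{enumerate}
\item If $\Psi$ is an automorphic form on $[G]/K^S$ that is orthogonal to all characters of $G(\A)$ trivial on $G(k)$, then $\mu_\varphi(\Psi)\ll_\Psi N^{-1/14}$.
\item Suppose that $\varphi$ generates an irreducible representation that is not isomorphic to its twist by any nontrivial such character. Then for every automorphic form $\Psi$ on $[G]/K^S$,
\[
\mu_\varphi(\Psi)=\mu(\Psi)+O_\Psi(N^{-1/14}).
\]
In particular, $\mu_\varphi\to\mu$ weakly on $[G]/K^S$ along any sequence of such forms with $N\to\infty$.
\end{enumerate}
\end{theorem}

Here and below, implied constants may depend on $V$, $L$, and $S$, but never on $\varphi$ or $\nn$. The characters in the theorem only record how the mass is divided among spinor genera. If $V$ has signature $(2n-1,2)$ at one real place and is definite at the others, then Theorem \ref{thm:QUE} applies to holomorphic forms of any weight on compact Shimura varieties of dimension $2n-1$, whether or not they are lifts. Signature $(2n,1)$ gives Maa{\ss} forms on compact hyperbolic manifolds, and totally definite spaces give algebraic modular forms.

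\begin{remark}
We do not improve the rate on the modular surface, and we do not treat $n\leq 4$ or noncompact quotients. No hypothesis on zeros of $L$-functions or toward the Ramanujan conjecture is needed. We do use Arthur's classification, in the weak form stated in Theorem \ref{thm:Arthur}. Like other applications of \cite{Arthur}, ours inherits its reliance on the twisted weighted fundamental lemma; see \cite{Shin} for a discussion.
\end{remark}

The proof begins by averaging the test function over the level group. Since $\mu_\varphi$ is $K(\nn)$-invariant,
\begin{equation}
\label{eqn:average}
\mu_\varphi(\Psi)=\mu_\varphi(\Psi_\nn),\qquad \Psi_\nn(x)=\int_{K(\nn)}\Psi(x\kappa)\,d\kappa,
\end{equation}
where $d\kappa$ is the Haar probability measure. If we think of $x$ as the lattice $xM$, then $\Psi_\nn(x)$ is an average of $\Psi$ over lattices in the genus of $L$ that contain $xM$. For $n=1$ this average has only one term. In general it has about $N^{n(n-1)/2}$ terms. They need not equidistribute, because a short vector of $xM$ lies in all of them. We show that this is the only obstruction.

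Let $\|\cdot\|_\pp$ be the norm on $V_\pp$ with unit ball $M_\pp$, and fix a Euclidean norm at each real place. For $x\in G(\A)$ and $0\neq v\in V(k)$, define
\[
H_x(v)=\prod_w\|x_w^{-1}v\|_w,\qquad H(x)=\min_{v\neq0}H_x(v).
\]
When $k=\mathbb{Q}$, the number $H(x)$ is comparable to the length of a shortest nonzero vector of $xM$.

\begin{theorem}
\label{thm:lattice}
If $\Psi$ is as in Theorem \ref{thm:QUE}(1), then for all $x\in[G]$,
\[
\Psi_\nn(x)\ll_\Psi H(x)^{-3/2}+N^{-1/5}.
\]
\end{theorem}

Deducing pointwise equidistribution from bounds for matrix coefficients is a familiar method \cite{COU}, and Chenevier \cite{Chenevier} used Arthur parameters in this way to study Kneser neighbors. In our problem, the passage from an $L^2$ bound to a pointwise bound loses the square root of the volume of $[G]/K(\nn)$, which is about $N^{n/2}$. This loss is too large for theta lifts from the metaplectic cover of $\SL_2$. We show that it is acceptable for the rest of the spectrum, and we estimate the theta lifts directly by the geometry of numbers.

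It remains to show that $\varphi$ has little mass where $H(x)$ is small. This is the only step that uses the Hecke eigenvalue equations.

\begin{theorem}
\label{thm:mass}
If $\varphi$ is a Hecke eigenform of level $\nn$, then
\[
\mu_\varphi(\{x\in[G]\colon H(x)\leq N^{1/21}\})\ll N^{-1/10}\log 2N.
\]
\end{theorem}

The use of Hecke operators to rule out concentration of mass goes back to Rudnick and Sarnak \cite{RS} and to Bourgain and Lindenstrauss \cite{BL}. Here the set lies along orbits of subgroups $\SO_{2n}\subset\SO_{2n+1}$. These retain far more than the square root of the number of Hecke neighbors, so counting returns is not enough. Shem-Tov and Silberman \cite{SS} met the same difficulty on hyperbolic $4$-manifolds. We handle it with a commutator estimate (Lemma \ref{lem:commutator}).

\begin{proof}[Proof of Theorem \ref{thm:QUE}]
We use \eqref{eqn:average}, bounding $\Psi_\nn$ by $\|\Psi\|_\infty$ where $H(x)\leq N^{1/21}$ and by Theorem \ref{thm:lattice} elsewhere. By Theorem \ref{thm:mass},
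\[
\mu_\varphi(\Psi)\ll_\Psi N^{-1/10}\log 2N+N^{-1/14}+N^{-1/5}.
\]
This proves (1). Under the hypothesis of (2), we have $\mu_\varphi(\chi)=\langle\chi\varphi,\varphi\rangle=0$ for each nontrivial character $\chi$, so the rate follows from (1). Weak convergence follows because automorphic forms are dense in $C([G]/K^S)$.
\end{proof}

\section{Properties of lattices and automorphic forms}
\label{sec:properties}

When we work at a single prime outside $S$, we write $q$ for its norm and $\varpi$ for a uniformizer.

\subsection{Lattices}
\label{subsec:lattices}

For $\fl\notin S$, the set $G(k_\fl)/K_\fl$ is the set of self-dual lattices in $V_\fl$. If $\Lambda$ is such a lattice and $w\in\Lambda$ is primitive with $Q(w)\in\fl^2$, then
\[
\Lambda[w]=\{v\in\Lambda\colon B(v,w)\in\fl\}+\fl^{-1}w
\]
is again self-dual. It depends only on the isotropic line spanned by $w$ in $\Lambda/\fl\Lambda$, every isotropic line arises, and distinct lines give distinct lattices \cite[Chapter 3]{CL}. These are the {\it neighbors} of $\Lambda$. We define $T_\fl\varphi(x)=\sum_g\varphi(xg)$, where $gL_\fl$ runs over the neighbors of $L_\fl$. The neighbor relation is symmetric, and $T_\fl$ is self-adjoint.

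For $x\in G(\A)$ and $0\neq v\in V(k)$, define an integral ideal $\qq_x(v)$ coprime to $S$ by
\[
|Q(v)|_\pp=|\qq_x(v)|_\pp\,\|x_\pp^{-1}v\|_\pp^2\qquad(\pp\notin S).
\]
Both $\qq_x(v)$ and $H_x(v)$ depend only on the line $kv$.

\begin{lemma}
\label{lem:height}
We have $\Nm\qq_x(v)\ll H_x(v)^2$. If $v$ and $v'$ are linearly independent, then $H_x(v)H_x(v')\gg N^{1/2}$.
\end{lemma}
\begin{proof}
The first bound follows from the product formula for $Q(v)\neq0$. For the second, $\Delta(v,v')=4Q(v)Q(v')-B(v,v')^2$ is nonzero because $V$ is anisotropic. Since $Q(U)\subset\pp^r$, we have $\Delta(M_\pp,M_\pp)\subset\pp^r$. The product formula now gives $1\ll N^{-1}H_x(v)^2H_x(v')^2$.
\end{proof}

Let $r=\mathrm{ord}_\pp\nn\geq1$. Then $U^*=\pp^{-r}U$, and $M_\pp^*/M_\pp=U^*/U$ is a split quadratic space of rank $2n$ over $\oo/\pp^r$. By a {\it Lagrangian} we mean a totally isotropic direct summand of rank $n$, such as $L_\pp/M_\pp$. The compact group $\SO(U)$ is contained in $K(\pp^r)$. The $\SO(U)$-orbit of $L_\pp/M_\pp$ has at least $q^{rn(n-1)/2}$ elements, since it contains the graph of every alternating $n\times n$ matrix over $\oo/\pp^r$.

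\begin{lemma}
\label{lem:level}
We have $K(\pp^r)=\SO(U)(K(\pp^r)\cap K_\pp)$ and $\mathrm{vol}(K(\pp^r))\gg_n q^{-nr}\mathrm{vol}(K_\pp)$.
\end{lemma}
\begin{proof}
An element $g\in K(\pp^r)$ has determinant $1$ on $M_\pp^*/\pp M_\pp^*$ and fixes the image of $e$. Hence it acts on $U^*/U$ with determinant $1$. By Hensel's lemma, some element of $\SO(U)$ has the same action. An element acting trivially on $M_\pp^*/M_\pp$ preserves $L_\pp$, so the first claim follows.

The group $K(\pp^r)\cap K_\pp$ has index at least $q^{rn(n-1)/2}$ in $K(\pp^r)$. It has index at most $2$ in the stabilizer of $M_\pp$ in $K_\pp$, which sends $e$ to $\pm e$ modulo $\pp^rM_\pp^*$. Since $M_\pp=\{v\in L_\pp\colon B(v,W)\subset\pp^r\}$, the index of this stabilizer in $K_\pp$ is at most the number of totally isotropic summands of rank $n$ in $L_\pp/\pp^rL_\pp$. That number is $O_n(q^{rn(n+1)/2})$.
\end{proof}

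It follows that the integral in \eqref{eqn:average} may be taken over $\prod_{\pp|\nn}\SO(U)$.

\subsection{Automorphic forms}

Because $[G]$ is compact, the space $\mathcal{A}$ of automorphic forms on $[G]$ is an orthogonal direct sum of irreducible representations. Let $\tau\subset\mathcal{A}$ be irreducible with a nonzero $K^S$-fixed vector. For $\pp\notin S$, the Satake parameter of $\tau_\pp$ lies in $\mathrm{Sp}_{2n}(\mathbb{C})$. Write the absolute values of its eigenvalues as $q^{\pm\nu_i}$ with $\nu_1\geq\cdots\geq\nu_n\geq0$, and put
\[
\sigma(\tau_\pp)=\sum_{i=1}^n\max\{\nu_i-\tfrac12,0\}.
\]

\begin{theorem}[Arthur]
\label{thm:Arthur}
There are unitary self-dual cuspidal representations $\pi_i$ of $\GL_{m_i}(\A)$, unramified outside $S$, and integers $h_1\geq h_2\geq\cdots\geq1$, such that each $m_ih_i$ is even, $\sum_im_ih_i=2n$, and the following holds. For each $\pp\notin S$, the Satake eigenvalues of $\tau_\pp$ are the numbers $\alpha q^{(h_i-1)/2-j}$, where $\alpha$ is a Satake eigenvalue of $\pi_{i,\pp}$ and $0\leq j<h_i$.
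\end{theorem}

This is a consequence of \cite{Arthur}. See \cite{BMM} for the statement for inner forms at almost all primes. A transfer that is compatible at every unramified prime is given in \cite{Shin}, and the two have the same cuspidal support by \cite{JS}.

Let $\psi$ be the standard character of $k\backslash\A$, and let $\omega$ be the associated Weil representation of the metaplectic group $\mathrm{Mp}_2(\A)$ on the Schwartz space of $V(\A)$. At the real places we use the usual dense subspace of polynomials times a Gaussian. With $\mathbf{n}(t)=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and $\mathbf{a}(u)=\left(\begin{smallmatrix}u&0\\0&1/u\end{smallmatrix}\right)$, we have
\[
\omega(\mathbf{n}(t))\Phi(v)=\psi(tQ(v))\Phi(v),\qquad \omega(\mathbf{a}(u))\Phi(v)=\epsilon(u)|u|^{m/2}\Phi(uv),\qquad|\epsilon(u)|=1.
\]
For $\pp\notin S$, the cover splits over $\SL_2(\oo_\pp)$, and this group fixes $\one_{L_\pp}$. For a genuine cusp form $f$ on $\mathrm{Mp}_2(\A)$, define
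\[
\theta(x,g;\Phi)=\sum_{v\in V(k)}\omega(g)\Phi(x^{-1}v),\qquad\Theta(x;f,\Phi)=\int_{\SL_2(k)\backslash\SL_2(\A)}\theta(x,g;\Phi)\overline{f(g)}\,dg.
\]
For a Hecke character $\eta$ with $\eta^2=1$, let $\chi_\eta$ be its composition with the spinor norm. The functions $\chi_\eta\Theta(\cdot\,;f,\Phi)$ span a subrepresentation $\mathcal{T}$ of $\mathcal{A}$.

\begin{theorem}[Ginzburg, Jiang, and Soudry]
\label{thm:GJS}
If the partial standard $L$-function $L^S(s,\tau\otimes\eta)$ has a pole at $s=\frac{m}{2}-1$, then there exist $\xi\in\tau$ and $\Phi$ such that
\[
f(g)=\int_{[G]}\theta(x,g;\Phi)\chi_\eta(x)\overline{\xi(x)}\,d\mu(x)
\]
is not identically zero.
\end{theorem}

This is the case of \cite[Theorem 1.1]{GJS} that concerns lifts to $\mathrm{Mp}_2$. It is stated there for some extension of $\tau$ to $\mathrm{O}(V)=G\times\{\pm1\}$. The integral over the second factor can be absorbed into $\Phi$.

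\begin{lemma}
\label{lem:gap}
If $\tau$ is not one-dimensional and is orthogonal to $\mathcal{T}$, then for all $\pp\notin S$,
\[
\sigma(\tau_\pp)-\frac{n(n-1)}{2}\leq\frac92-2n.
\]
\end{lemma}
\begin{proof}
We first show that $h_1\leq2n-4$. If $h_1>n$, then $m_1=1$, so $h_1$ is even and $\pi_1$ is a character $\eta$ with $\eta^2=1$. If $h_1=2n$, then $\tau_\pp$ is one-dimensional, and so is $\tau$ by strong approximation for the spin group.

Suppose that $h_1=2n-2$. Then $L^S(s,\tau\otimes\eta)$ has the factor $\zeta_k^S(s-n+\frac32)$, and its other factors converge absolutely at $s=n-\frac12$. It therefore has a pole there. Let $f$ be as in Theorem \ref{thm:GJS}. Since $V$ is anisotropic, the constant term of $f$ is $\omega(g)\Phi(0)\langle\chi_\eta,\xi\rangle=0$. Thus $f$ is a cusp form, and $\langle\chi_\eta\Theta(\cdot\,;f,\Phi),\xi\rangle=\|f\|^2\neq0$. This contradicts the hypothesis.

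Write $q^\beta$ for the absolute values of the Satake eigenvalues of $\pi_{i,\pp}$. The numbers $\beta$ sum to zero, and $|\beta|<\frac12$ by \cite{JS}. For every real $X$, we have $\sum_{j\geq0}\max\{X-\frac12-j,0\}\leq\frac12X^2$. Taking $X=\beta+\frac12(h_i-1)$ and summing, we obtain
\[
8\sigma(\tau_\pp)\leq\sum_im_i((h_i-1)^2+1).
\]
The function $((h-1)^2+1)/h$ is nondecreasing on the positive integers. Put $h=\max\{h_1,n\}$, so that $n\leq h\leq2n-4$. If $h_1\leq n$, then all $h_i$ are at most $n$. Otherwise $m_1=1$ and $\sum_{i\geq2}m_ih_i=2n-h$. In both cases,
\[
8\sigma(\tau_\pp)\leq(h-1)^2+(2n-h-1)^2+2\leq(2n-5)^2+11,
\]
which is the stated bound.
\end{proof}

\begin{lemma}
\label{lem:spherical}
Each $K^S$-invariant element of $\mathcal{T}$ is a finite sum of functions $\chi_\eta\Theta(\cdot\,;f,\Phi)$ such that for all $\pp\notin S$, the character $\eta$ is unramified at $\pp$, we have $\Phi_\pp=\one_{L_\pp}$, and $f$ is invariant under $\SL_2(\oo_\pp)$.
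\end{lemma}
\begin{proof}
Start with any expression in which each $\Phi$ is a pure tensor, and average over $K^S$. This replaces $\Phi_\pp(v)$ with $\int_{K_\pp}\chi_\eta(\kappa)\Phi_\pp(\kappa^{-1}v)\,d\kappa$. Every $v\in V_\pp$ is orthogonal to a hyperbolic plane in $L_\pp$, and every unit is the spinor norm of a rotation of that plane. The terms with $\eta$ ramified at $\pp$ therefore vanish.

In the other terms, $\Phi_\pp$ is $K_\pp$-invariant. The group $K_\pp$ is transitive on the primitive vectors of $L_\pp$ with a given value of $Q$. Hence $\Phi_\pp$ is a finite linear combination of the functions $\psi(tQ(v))\one_{\pp^jL_\pp}(v)$, each of which is a multiple of some $\omega(g)\one_{L_\pp}$. At the finitely many primes where this is needed, we move $g$ onto $f$ by a change of variables. We may then average $f$ over $\prod_{\pp\notin S}\SL_2(\oo_\pp)$.
\end{proof}

\section{Proof of Theorem \ref{thm:mass}}
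\label{sec:mass}

Put $A=N^{1/21}$. Let $\fl\notin S$ be a prime of norm $q$ that does not divide $\nn$. For $j\geq0$, define
\[
Y_j=Y_j(\fl)=G(k)\backslash\{(x,kv)\colon\mathrm{ord}_\fl\,\qq_x(v)=2j,~H_x(v)\leq Aq^j\}/K_\fl,
\]
where $x\in G(\A)$ and $kv$ is a line in $V(k)$. We give $Y_j$ the measure that comes from $\mu$ and counting measure on lines. On $Y_j$, the quantity $q^{-j}H_x(v)$ is unchanged when we move to a neighbor at $\fl$ and update $j$. Therefore $T_\fl$, acting on the variable $x$, is a self-adjoint operator on $\bigoplus_jL^2(Y_j)$. Denote its blocks by $T_{ij}\colon L^2(Y_j)\to L^2(Y_i)$, so that $T_{ij}^*=T_{ji}$.

\subsection{A local inequality}

Given $(x,kv)\in Y_j$, let $v_0\in k_\fl v$ be such that $Q(v_0)$ is a unit. Then $\varpi^jv_0$ is primitive in $\Lambda=x_\fl L_\fl$. We call $j$ the {\it depth} of $\Lambda$. From the definition of $\Lambda[w]$, its depth is
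\begin{itemize}
\item $j+1$ if $w$ is not orthogonal to $\varpi^jv_0$ modulo $\fl$;
\item $j-1$ if $j\geq1$ and $w$ is proportional to $\varpi^jv_0$ modulo $\fl$;
\item $j$ otherwise.
\end{itemize}
A lattice of depth $j\geq1$ thus has a unique neighbor of depth $j-1$, which we call its {\it parent}. It has $q^{2n-1}$ neighbors of depth $j+1$. If $j=0$, let $E$ be the orthogonal complement of $v_0$ in $\Lambda/\fl\Lambda$. The neighbors of depth $0$ correspond to the isotropic lines in $E$, of which there are at most $2q^{2n-2}$. Those of depth $1$ correspond to the vectors $v_0+y$ with $y\in E$ and $Q(y)=-Q(v_0)$, of which there are $q^{2n-1}\pm q^{n-1}$. Consequently,
\begin{equation}
\label{eqn:blocks}
\|T_{10}F\|^2\asymp q^{2n-1}\|F\|^2,\qquad\|T_{01}\|^2\ll q^{2n-1},\qquad\|T_{12}\|^2\ll q^{2n-1}.
\end{equation}

The diagonal blocks $T_{00}$ and $T_{11}$ may be much larger than the blocks in \eqref{eqn:blocks}. The next lemma shows that $T_{10}$ nearly intertwines them.

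\begin{lemma}
\label{lem:commutator}
The operator $R=T_{11}T_{10}-T_{10}T_{00}$ satisfies $\|R\|\leq2q^{2n-1}$.
\end{lemma}
\begin{proof}
Let $\Lambda$ have depth $0$, and let $y\in E$ satisfy $Q(y)=-Q(v_0)$. Lift $y$ to a vector in $\Lambda\cap v_0^\perp$ for which this equation holds exactly. Let $\Lambda^\flat$ be the orthogonal complement of $v_0$ and $y$ in $\Lambda$. The corresponding neighbor of depth $1$ is
\[
\Lambda_y=\fl^{-1}(y+v_0)+\fl(y-v_0)+\Lambda^\flat.
\]
The neighbors of $\Lambda_y$ of depth $1$ are the lattices $\Lambda'=\Lambda_y[w+t\varpi v_0]$. Here $t$ runs over $\oo/\fl$, and $w$ runs over isotropic vectors of $\Lambda^\flat$ that represent the isotropic lines of $\Lambda^\flat/\fl\Lambda^\flat$.

We claim that the parent $\Lambda'[\varpi v_0]$ of $\Lambda'$ is $\Lambda[w]$. The parent contains $v_0$. It also contains $\varpi^{-1}w+tv_0$, the vector $y+v_0$, and every $u\in\Lambda^\flat$ with $B(u,w)\in\fl$, because each of these lies in $\Lambda'$ and pairs with $\varpi v_0$ into $\fl$. These vectors generate $\Lambda[w]$. Both lattices are self-dual, so they are equal.

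Since $t$ takes $q$ values, it follows that
\[
RF(\Lambda_y)=\sum_w(q\one_{B(w,y)=0}-1)F(\Lambda[w]),
\]
where $w$ now runs over the isotropic lines in $E$. Call the right side $\mathcal{R}(y)$, and regard it as a function on all of $E$. The functions $q\one_{B(w,y)=0}-1$ are pairwise orthogonal on $E$ and have mean square $q-1$. Hence
\[
\sum_{y\in E}|\mathcal{R}(y)|^2=q^{2n}(q-1)\sum_w|F(\Lambda[w])|^2.
\]
The function $\mathcal{R}$ is invariant under scaling, and the quadric $Q(y)=-Q(v_0)$ has $(q-1)/2$ disjoint dilates. The sum over that quadric is therefore at most $2q^{2n}\sum_w|F(\Lambda[w])|^2$. Integrating over $Y_0$ gives $\|RF\|^2\leq2q^{2n}\cdot2q^{2n-2}\|F\|^2$.
\end{proof}

Let $\varphi_j$ be the pullback of $\varphi$ to $Y_j$. It is square-integrable because the fibers of $Y_j\to[G]/K_\fl$ have bounded size.

\begin{lemma}
\label{lem:three}
We have $\|\varphi_0\|^2\ll\|\varphi_1\|^2+\|\varphi_2\|^2$ with an absolute implied constant.
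\end{lemma}
\begin{proof}
Let $\lambda\in\mathbb{R}$ be the eigenvalue of $T_\fl$ on $\varphi$. Then
\[
(\lambda-T_{00})\varphi_0=T_{01}\varphi_1,\qquad(\lambda-T_{11})\varphi_1=T_{10}\varphi_0+T_{12}\varphi_2.
\]
The first equation gives $(\lambda-T_{11})T_{10}\varphi_0=T_{10}T_{01}\varphi_1-R\varphi_0$. We pair the second equation with $T_{10}\varphi_0$ and use the self-adjointness of $T_{11}$ to find that
\[
\|T_{10}\varphi_0\|^2=\|T_{01}\varphi_1\|^2-\langle\varphi_1,R\varphi_0\rangle-\langle T_{12}\varphi_2,T_{10}\varphi_0\rangle.
\]
By \eqref{eqn:blocks} and Lemma \ref{lem:commutator}, this yields $\|\varphi_0\|^2\ll\|\varphi_1\|^2+\|\varphi_0\|(\|\varphi_1\|+\|\varphi_2\|)$, which suffices.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mass}}

We may assume that $N$ is large. Let $\mathcal{P}$ be the set of primes $\fl\notin S$ with $\fl\nmid\nn$ and $N^{1/10}\leq\Nm\fl\leq2N^{1/10}$. By the prime ideal theorem, $\#\mathcal{P}\gg N^{1/10}/\log N$.

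For $\fl\in\mathcal{P}$, we have $Aq^2\leq4N^{26/105}$, and $\frac{26}{105}<\frac14$. By Lemma \ref{lem:height}, for each $x$ there is at most one line $kv$ with $H_x(v)\leq4N^{26/105}$. We may therefore regard $Y_0(\fl)$, $Y_1(\fl)$, and $Y_2(\fl)$ as subsets of $[G]$.

If $(x,kv)\in Y_j(\fl)$, then Lemma \ref{lem:height} shows that the part of $\qq_x(v)$ coprime to $\fl$ has norm $O(A^2)$. This is less than $N^{1/10}$. So for $j\in\{1,2\}$, the only member of $\mathcal{P}$ dividing $\qq_x(v)$ is $\fl$. It follows that the sets $Y_j(\fl)$ with $\fl\in\mathcal{P}$ and $j\in\{1,2\}$ are pairwise disjoint. Similarly, if $H_x(v)\leq A$, then no member of $\mathcal{P}$ divides $\qq_x(v)$. Hence $Y_0(\fl)=\{x\colon H(x)\leq A\}$ for every $\fl\in\mathcal{P}$. Summing Lemma \ref{lem:three} over $\mathcal{P}$, we conclude that
\[
\#\mathcal{P}\cdot\mu_\varphi(\{x\colon H(x)\leq A\})\ll\sum_{\fl\in\mathcal{P}}\big(\mu_\varphi(Y_1(\fl))+\mu_\varphi(Y_2(\fl))\big)\leq1.
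\]
This proves the theorem.\qed

\section{Proof of Theorem \ref{thm:lattice}}
\label{sec:lattice}

\subsection{Forms orthogonal to the theta lifts}

Let $\pp\mid\nn$ and $r=\mathrm{ord}_\pp\nn$. Let $c_\tau$ be the spherical matrix coefficient of $\tau_\pp$, normalized by $c_\tau(1)=1$.

\begin{lemma}
\label{lem:local_norm}
There is a constant $C$, depending only on $n$, such that
\[
\int_{\SO(U)}|c_\tau(\kappa)|\,d\kappa\leq(r+1)^Cq^{r(\sigma(\tau_\pp)-n(n-1)/2)}.
\]
\end{lemma}
\begin{proof}
Put $\mathcal{L}=L_\pp/M_\pp$. The Cartan coordinates $a_1\geq\cdots\geq a_n\geq0$ of $\kappa$ are determined by
\[
L_\pp/(L_\pp\cap\kappa L_\pp)\cong\mathcal{L}/(\mathcal{L}\cap\kappa\mathcal{L})\cong\bigoplus_i\oo/\pp^{a_i}.
\]
In particular, $a_1\leq r$ and $\mathcal{L}\cap\kappa\mathcal{L}\cong\bigoplus_i\oo/\pp^{r-a_i}$. For $1\leq t\leq r$, let $s_t$ be the number of cyclic factors of $\mathcal{L}\cap\kappa\mathcal{L}$ of length at least $t$. Put $\rho_i=n-i+\frac12$. Macdonald's formula \cite{Macdonald} gives the standard bound
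\begin{equation}
\label{eqn:Macdonald}
|c_\tau(\kappa)|\ll_n(r+1)^{n^2}q^{\sum_ia_i(\nu_i-\rho_i)}=(r+1)^{n^2}\prod_{t=1}^rq^{\sum_{i\leq n-s_t}(\nu_i-\rho_i)}.
\end{equation}

We claim that a given sequence $(s_t)$ occurs with probability
\begin{equation}
\label{eqn:prob}
\ll_n\prod_{t=1}^rq^{-s_t(s_t-1)/2}.
\end{equation}
Choose a hyperbolic basis of $U^*/U$ that extends a basis of $\mathcal{L}$. Every Lagrangian is the graph of an alternating matrix over one of the $2^n$ coordinate Lagrangians. Its intersection with $\mathcal{L}$ is then isomorphic to the kernel of a principal submatrix. Since the orbit of $\mathcal{L}$ has at least $q^{rn(n-1)/2}$ elements, it suffices to prove \eqref{eqn:prob} for the kernel of a uniformly random alternating matrix $X$ over $\oo/\pp^r$ of size $s_0\leq n$.

By counting the possible radicals, we see that $X\bmod\pp$ has corank $s_1$ with probability $O_n(q^{-s_1(s_1-1)/2})$, and the implied constant is $1$ when $s_1=s_0$. Fix this reduction and choose a basis adapted to its radical. The Schur complement of the invertible block of $X$ is $\varpi X'$, where $X'$ is a uniformly random alternating matrix of size $s_1$ over $\oo/\pp^{r-1}$. The kernel of $X'$ has invariants $s_2,\ldots,s_r$. We iterate, noting that the sequence $(s_t)$ decreases at most $n$ times. This proves \eqref{eqn:prob}.

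For every $0\leq s\leq n$, we have
\[
\sum_{i\leq n-s}(\nu_i-\rho_i)-\frac{s(s-1)}{2}=\sum_{i\leq n-s}\Big(\nu_i-\frac12\Big)-\frac{n(n-1)}{2}\leq\sigma(\tau_\pp)-\frac{n(n-1)}{2}.
\]
We multiply \eqref{eqn:Macdonald} by \eqref{eqn:prob} and sum over the at most $(r+1)^n$ choices of $(a_i)$.
\end{proof}

\begin{lemma}
\label{lem:generic}
If $\tau$ is as in Lemma \ref{lem:gap} and $\Psi\in\tau$ is $K^S$-invariant, then $\|\Psi_\nn\|_\infty\ll_\Psi N^{-1/5}$.
\end{lemma}
\begin{proof}
The map $\Psi\mapsto\Psi_\nn$ is an orthogonal projection. By Lemmas \ref{lem:level}, \ref{lem:gap}, and \ref{lem:local_norm},
\begin{equation}
\label{eqn:L2}
\|\Psi_\nn\|^2=\langle\Psi_\nn,\Psi\rangle=\|\Psi\|^2\prod_{\pp|\nn}\int_{\SO(U)}c_\tau(\kappa)\,d\kappa\ll_\varepsilon N^{9/2-2n+\varepsilon}\|\Psi\|^2.
\end{equation}
The same bound holds for each Lie derivative $\mathcal{D}\Psi$, and $\mathcal{D}\Psi_\nn=(\mathcal{D}\Psi)_\nn$.

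Let $J$ be the product of $K(\nn)$ and a compact open subgroup of $\prod_{\pp\in S}G(k_\pp)$ that fixes $\Psi$. By Lemma \ref{lem:level}, we have $\mathrm{vol}(J)\gg_{\Psi,\varepsilon}N^{-n-\varepsilon}$. Let $\Omega$ be a small fixed neighborhood of the identity in $G(k\otimes\mathbb{R})$. Then $x\Omega J$ injects into $[G]$ for every $x$. Indeed, if $\gamma\in G(k)$ lies in $x\Omega\Omega^{-1}Jx^{-1}$, then its characteristic polynomial has coefficients in $\oo$ and is close to $(X-1)^m$ at every real place. So $\gamma$ is unipotent, and $\gamma=1$ because $G$ is anisotropic.

The Sobolev inequality on $\Omega$ and \eqref{eqn:L2} now give, for a fixed finite set of operators $\mathcal{D}$,
\[
|\Psi_\nn(x)|^2\ll\mathrm{vol}(J)^{-1}\sum_{\mathcal{D}}\|\mathcal{D}\Psi_\nn\|^2\ll_{\Psi,\varepsilon}N^{9/2-n+2\varepsilon}.
\]
The lemma follows because $n\geq5$.
\end{proof}

\subsection{Theta lifts}

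For $\dd\mid\nn$, let $M(\dd)$ be the lattice with $M(\dd)_\pp=\oo_\pp e\perp\dd^{-1}U$ for $\pp\mid\nn$ and $M(\dd)_\pp=L_\pp$ at the other primes. We first convert the average over $\SO(U)$ into averages over $\SL_2(\oo_\pp)$. For $0\leq j\leq r/2$, put
\[
\mathcal{B}_j=\sum_{\gamma\in\SL_2(\oo_\pp)/\Gamma_0(\pp^{r-2j})}\omega(\gamma)\one_{M(\pp^j)_\pp}.
\]
We say that $\gamma\in\SL_2(\oo_\pp)$ has {\it type} $l$ if its lower left entry $c$ satisfies $\min\{\mathrm{ord}_\pp c,r\}=r-l$. At most $q^l$ cosets of $\Gamma_0(\pp^r)$ have type $l$.

\begin{lemma}
\label{lem:Weil}
The function $\one_{M_\pp}$ is $\Gamma_0(\pp^r)$-invariant. If $\gamma$ has type $l$, then $|\omega(\gamma)\one_{M_\pp}|=q^{-nl}\one_{M(\pp^l)_\pp}$. Moreover, there are constants $0\leq\alpha_j\leq q^{-nj}$ such that
\[
\int_{\SO(U)}\one_{L_\pp}(\kappa^{-1}v)\,d\kappa=\sum_{0\leq j\leq r/2}\alpha_j\mathcal{B}_j(v).
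\]
\end{lemma}
\begin{proof}
Every function here has the tensor factor $\one_{\oo_\pp e}$, which is fixed by $\SL_2(\oo_\pp)$. We omit it and work on the split space $U\otimes k_\pp$, where the Weil representation is a representation of $\SL_2(k_\pp)$ with trivial Weil index. The function $\one_U$ is fixed by $\mathbf{n}(\pp^{-r})$ and $\mathbf{a}(\oo_\pp^\times)$. The Weyl element $\mathbf{w}=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ sends it to $q^{-nr}\one_{U^*}$, which is fixed by $\mathbf{n}(\pp^r)$. This gives the invariance under $\Gamma_0(\pp^r)$.

The cosets of type $r$ are represented by $\mathbf{n}(t)\mathbf{w}$ with $t\in\oo/\pp^r$, and
\[
\omega(\mathbf{n}(t)\mathbf{w})\one_U=q^{-nr}\psi(tQ)\one_{\pp^{-r}U}.
\]
For $0<l<r$, the cosets of type $l$ are represented by $\gamma_c=\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$, where $c$ runs over the classes modulo $\pp^r$ of valuation $r-l$. Since $\gamma_c=\mathbf{n}(1/c)\mathbf{a}(1/c)\mathbf{w}\mathbf{n}(1/c)$, we have
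\[
\omega(\gamma_c)\one_U=q^{-nl}\psi(Q/c)\one_{\pp^{-l}U}.
\]
This proves the second claim.

Put $z=q^{1-n}$. Let $E_{j,l}$ be the indicator function of $\{v\in\pp^{-j-l}U\colon Q(v)\in\pp^{r-2j-l}\}$. Put $\mathcal{E}_j=\sum_{l=0}^{r-2j}z^lE_{j,l}$, which is zero when $2j>r$. Summing the two formulas above by orthogonality of characters gives
\[
\mathcal{B}_0=\sum_{l=0}^rz^lE_{0,l}-\frac1q\sum_{l=1}^{r-1}z^lE_{1,l-1}=\mathcal{E}_0-q^{-n}\mathcal{E}_1.
\]
The same calculation with $(\pp^{-j}U,r-2j)$ in place of $(U,r)$ gives $\mathcal{B}_j=\mathcal{E}_j-q^{-n}\mathcal{E}_{j+1}$. Therefore
\begin{equation}
\label{eqn:inversion}
\mathcal{E}_i=\sum_{i\leq j\leq r/2}q^{-n(j-i)}\mathcal{B}_j.
\end{equation}

The integral in the lemma is $1$ on $U$ and $0$ outside $U^*$. Suppose that $v=\varpi^{-l}u$ with $u$ primitive in $U$ and $1\leq l\leq r$. Then $\kappa^{-1}v\in W\oplus W'$ exactly when $\kappa^{-1}u$ lies in the image of $\pp^rW'$ in $U/\pp^lU$. This forces $u$ to be isotropic modulo $\pp^l$ for the unimodular form $\varpi^{-r}Q$, that is, $Q(v)\in\pp^{r-l}$. There are $(q^n-1)(q^{n-1}+1)q^{(l-1)(2n-1)}$ primitive isotropic vectors modulo $\pp^l$, and $\SO(U)$ permutes them transitively. Of these, $(q^n-1)q^{(l-1)n}$ lie in the image of $\pp^rW'$. The integral is the ratio, which is $z^l/(1+z)$.

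The set of such $v$ has indicator function $E_{0,1}-E_{0,0}$ when $l=1$ and $E_{0,l}-E_{1,l-2}$ when $l\geq2$. Hence the integral equals $(\mathcal{E}_0-z^2\mathcal{E}_1)/(1+z)$. By \eqref{eqn:inversion}, we may take $\alpha_0=1/(1+z)$ and $\alpha_j=q^{-nj}(1-q^{2-n})/(1+z)$ for $j\geq1$.
\end{proof}

Let $f$ and $\Phi$ be as in Lemma \ref{lem:spherical}. Let $\Phi_{M(\dd)}$ be obtained from $\Phi$ by replacing $\one_{L_\pp}$ with $\one_{M(\dd)_\pp}$ for all $\pp\notin S$. Put $I(\nn)=\prod_{\pp|\nn}[\SL_2(\oo_\pp):\Gamma_0(\pp^r)]$.

\begin{lemma}
\label{lem:theta}
For all $x\in[G]$, we have $I(\nn)\Theta(x;f,\Phi_M)\ll_{f,\Phi}H(x)^{-3/2}+N^{-3/4}$.
\end{lemma}
\begin{proof}
Write $H=H(x)$. Write $g\in\SL_2(\A)$ as $\mathbf{n}(t)\mathbf{a}(u)\gamma$ with $\gamma$ in the standard maximal compact subgroup. Let $\dd=\prod_{\pp|\nn}\pp^{l}$, where $l$ is the type of $\gamma_\pp$. Put
\[
d=\Nm\dd,\qquad y=|u|^2,\qquad y'=yN/d^2.
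\]
By Lemma \ref{lem:Weil},
\begin{equation}
\label{eqn:majorant}
|\omega(g)\Phi_M(v)|\leq y^{m/4}d^{-n}\Phi^+_\dd(uv).
\end{equation}
Here $\Phi^+_\dd$ is the product of $\one_{M(\dd)_\pp}$ for $\pp\notin S$, the indicator function of a fixed lattice for $\pp\in S$, and a fixed rapidly decreasing function on $V\otimes_{\mathbb{Q}}\mathbb{R}$.

{\it Step 1: Unfolding.} Let $P$ be the upper triangular subgroup of $\SL_2$. The usual height on $\GL_2(\A)$ is $|\det g|/\|(0,1)g\|^2$. If $\nu$ is a finite idele generating $\nn$, then $y'$ is the height of $g\,\mathrm{diag}(\nu^{-1},1)$. By reduction theory, there is a constant $0<c_0<1$, depending only on $k$, such that each point of $\SL_2(k)\backslash\SL_2(\A)$ has a lift to $P(k)\backslash\SL_2(\A)$ with $y'\geq c_0$. It has at most one lift with $y'>1$. The integral defining $\Theta$ is therefore the integral over the region $y'>1$ of $P(k)\backslash\SL_2(\A)$, up to an error bounded by the integral of the absolute value over $c_0\leq y'\leq1$.

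In the region $y'>1$, the term $v=0$ of the theta series integrates to zero because $f$ is cuspidal. The measure is $y^{-1}dt\,d^\times u\,d\gamma$, and the $\gamma$ that give a fixed $\dd$ have measure at most $d/I(\nn)$. Since $f$ is bounded, \eqref{eqn:majorant} implies that
\begin{equation}
\label{eqn:unfolded}
I(\nn)\Theta(x;f,\Phi_M)\ll\sum_{\dd|\nn}d^{1-n}\Big(\Big(\frac{d^2}{N}\Big)^{m/4-1}+\int_{y'\geq c_0}y^{m/4-1}Z_\dd(y)\frac{dy}{y}\Big),
\end{equation}
where
\[
Z_\dd(y)=\sup_{|u|^2=y}\sum_{0\neq v\in V(k)}\Phi^+_\dd(ux^{-1}v).
\]

{\it Step 2: Counting lattice points.} Write $\nn\dd^{-2}=\mathfrak{a}\mathfrak{b}^{-1}$ with $\mathfrak{a}$ and $\mathfrak{b}$ coprime integral ideals of norms $a$ and $b$. Then $b\leq d$ and $y'=ya/b$. Outside $S$, the form $Q$ takes values in $\mathfrak{b}^{-1}$ on $M(\dd)$. It takes values in $\mathfrak{a}\mathfrak{b}^{-1}$ on the sublattice of index $a$ given locally by $\mathfrak{a}e\perp\dd^{-1}U$.

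Put $D=[k:\mathbb{Q}]$ and fix $u$. Consider the $v\in V(k)$ for which the finite part of $\Phi^+_\dd(ux^{-1}v)$ is nonzero. The archimedean components $\xi$ of the vectors $ux^{-1}v$ form a lattice $\Lambda$ in $V\otimes_{\mathbb{Q}}\mathbb{R}$. For $v\neq0$, we have
\[
\prod_w|Q(u_wx_w^{-1}v)|_w=y,\qquad\prod_w\|u_wx_w^{-1}v\|_w\geq y^{1/2}H.
\]
These give $y\ll b|\xi|^{2D}$ and $y^{1/2}H\ll d|\xi|^D$. Thus every nonzero $\xi\in\Lambda$ satisfies
\begin{equation}
\label{eqn:minimum}
|\xi|^{2D}\gg y/y_0,\qquad y_0=\min\{b,d^2/H^2\}.
\end{equation}
In the same way, $|\xi|^{2D}\gg ya/b$ for the nonzero vectors of a sublattice of index $a$.

Let $\mathcal{N}(T)=\#\{\xi\in\Lambda\colon|\xi|^{2D}\leq Ty/b\}$. The last two bounds give $\mathcal{N}(1)\ll1$ and $\mathcal{N}(a)\ll a$. The number of points of $\Lambda$ in the ball of radius $\varrho$ about the origin is comparable to $\prod_i\max\{1,\varrho/\lambda_i\}$, where the $\lambda_i$ are the successive minima. The logarithm of this product is convex in $\log\varrho$. Hence $\mathcal{N}(T)\ll1+T$ for all $T\leq a/c_0$. When $y'\geq c_0$, we may take $T=b/y$. So the ball of radius $\varrho\geq1$ contains $O(\varrho^{mD}(1+b/y))$ points of $\Lambda$. By \eqref{eqn:minimum} and the rapid decay of $\Phi^+_\dd$,
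\[
Z_\dd(y)\ll(1+b/y)(1+y/y_0)^{-m}\qquad(y'\geq c_0).
\]

{\it Step 3: Summation.} Since $m\geq11$ and $y_0\leq b\leq d$, the integral in \eqref{eqn:unfolded} is
\[
\ll by_0^{m/4-2}\leq d\cdot d^{(m-11)/4}(d^2/H^2)^{3/4}=d^{n/2}H^{-3/2}.
\]
Since $d^2/N\leq d$, we also have
\[
(d^2/N)^{m/4-1}\leq d^{(m-7)/4}(d^2/N)^{3/4}=d^{n/2}N^{-3/4}.
\]
The lemma follows because $\sum_\dd d^{1-n/2}\leq\zeta_k(\frac32)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lattice}}

Decompose $\Psi$ into its projection to $\mathcal{T}$ and a part orthogonal to $\mathcal{T}$. The projection is equivariant, so both parts are $K^S$-invariant and have no one-dimensional constituents. The second part is a finite sum of forms covered by Lemma \ref{lem:generic}, and it contributes $O_\Psi(N^{-1/5})$.

For the first part, we may assume that $\Psi=\chi_\eta\Theta(\cdot\,;f,\Phi)$ is as in Lemma \ref{lem:spherical}. Spinor norms of elements of $\SO(U)$ are represented by units, so $\chi_\eta$ is trivial on $\SO(U)$. We apply Lemma \ref{lem:Weil} at each $\pp\mid\nn$ and use the invariance of $f$ under $\SL_2(\oo_\pp)$. This gives
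\[
|\Psi_\nn(x)|\leq\sum_{\cc^2|\nn}(\Nm\cc)^{-n}I(\nn\cc^{-2})|\Theta(x;f,\Phi_{M(\cc)})|.
\]

The lattice $M(\cc)$ is a translate of the lattice \eqref{eqn:level} of level $\nn\cc^{-2}$. The translating element of $G(\A)$ scales $W$ by a local generator of $\cc^{-1}$ and $W'$ by its inverse. Lemma \ref{lem:theta} therefore applies to $M(\cc)$, with heights measured using $M(\cc)$. Since $M(\cc)\subset\cc^{-1}M$, these heights are at least $H(x)/\Nm\cc$. We conclude that
\[
\Psi_\nn(x)\ll_\Psi\sum_\cc(\Nm\cc)^{3/2-n}\big(H(x)^{-3/2}+N^{-3/4}\big)\ll H(x)^{-3/2}+N^{-3/4}.
\]
This proves the theorem.\qed

\end{document}
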